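\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,fullpage}

\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{thm}[subsection]{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{rem}[subsection]{Remark}
\newtheorem{para}[subsection]{}

\newcommand{\A}{\mathscr{A}}
\newcommand{\B}{\mathscr{B}}
\newcommand{\C}{\mathscr{C}}
\newcommand{\I}{\mathscr{I}}
\newcommand{\J}{\mathscr{J}}
\newcommand{\K}{\mathscr{K}}
\newcommand{\M}{\mathscr{M}}
\newcommand{\N}{\mathscr{N}}
\newcommand{\cP}{\mathscr{P}}
\newcommand{\Q}{\mathscr{Q}}
\newcommand{\V}{\mathscr{V}}
\newcommand{\W}{\mathscr{W}}
\newcommand{\Z}{\mathscr{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\act}{\triangleright}
\newcommand{\bJ}{\mathbf{J}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\HH}{\mathrm{H}}
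\newcommand{\p}{\mathfrak{p}}
\newcommand{\rev}{\mathsf{rev}}
\newcommand{\Ev}{\mathsf{Ev}}
\newcommand{\gen}[1]{\langle #1\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\stab}{stab}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\thick}{thick}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Spc}{Spc}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Cen}{Cen}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Vect}{Vec}
\DeclareMathOperator{\cone}{cone}

\begin{document}

\title{\large\textbf{Central generation of thick ideals:\\ Balmer spectra of non-braided finite tensor categories}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every thick two-sided ideal in the stable category of a finite tensor category $\C$ is generated by objects of the Drinfeld centre, in any characteristic and with no hypothesis on cohomology. We deduce that the noncommutative Balmer spectrum of $\C$ is a closed subspace of the Balmer spectrum of its centre, namely the support of one explicit object. This settles the problem of central generation for finite tensor categories, which arises in work of Negron and Pevtsova, and shows that a comparison map of Vashaw is always injective. The proof treats $\C$ as a bigraded category and passes to its category of graded endofunctors. It gives a general correspondence between thick submodules of an exact module category and thick one-sided ideals of the dual category, with an analogue for localizing subcategories. As an application, we show that the finite generation conjecture of Etingof and Ostrik and the spectrum conjecture of Nakano, Vashaw, and Yakimov hold for $\C$ as soon as they both hold for its centre. In particular, they hold for all group-theoretical categories and for the Morita classes of many Frobenius kernels.
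\end{abstract}

\tableofcontents

\section{Introduction}

A finite tensor category $\C$, such as the category of finite-dimensional modules over a finite-dimensional Hopf algebra, has a \textit{stable category} $\stab\C$ that is both triangulated and monoidal. Its objects can rarely be classified, so one tries instead to classify its \textit{thick ideals}. For finite groups this was done by Benson, Carlson, and Rickard \cite{BCR}. For braided $\C$, the thick ideals are encoded by Balmer's spectrum of prime ideals \cite{Bal}. Buan, Krause, and Solberg \cite{BKS} and Nakano, Vashaw, and Yakimov \cite{NVY1} extended the spectrum to the non-braided case, where much of the commutative theory fails. For example, there are Hopf algebras with modules $X$ and $Y$ such that $X\otimes Y$ is projective and $Y\otimes X$ is not \cite{BW}.

Every finite tensor category $\C$ does, however, receive a tensor functor $F:\Z(\C)\to\C$ from a braided one, its Drinfeld centre. This leads to the \textit{problem of central generation}: is every thick two-sided ideal of $\stab\C$ generated by objects in the image of $F$? Negron and Pevtsova need a weaker property, generation by objects that centralize the simple objects, as the hypothesis of their classification criterion \cite[Proposition 5.2]{NP}. They obtain it when tensor products of simple objects are semisimple (the \textit{Chevalley property}). Vashaw \cite{Va} showed that $F$ induces a continuous map
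$$f:\Spc(\stab\C)\longrightarrow\Spc(\stab\Z(\C)).$$
He gave conditions under which $f$ is injective or surjective, and proved that it is a homeomorphism for certain Hopf algebras. Central generation also appears as a hypothesis in work of De Deyn and Miller \cite{DM}. To our knowledge, both central generation and the injectivity of $f$ have remained open for general $\C$.

In this paper we prove both statements for every finite tensor category. Let $\mathsf{I}$ be the left adjoint of $F$, and put $c(X)=\mathsf{I}(X\otimes X^\vee)$ and $L=\mathsf{I}(\one)$. We show that $X$ and $Fc(X)$ generate the same thick ideal, and that $F$ induces a bijection
$$\{\text{thick ideals of $\stab\Z(\C)$ contained in $\gen{L}$}\}\;\cong\;\{\text{thick two-sided ideals of $\stab\C$}\}$$
(Theorem \ref{thm:central}). We then show that $f$ is a homeomorphism onto the support of $L$ (Theorem \ref{thm:spc}). Thus the noncommutative spectrum of any finite tensor category is a closed subspace of the spectrum of a braided one. The bijection also holds for localizing ideals (Corollary \ref{cor:loc}).

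Our method resembles the approach of Lucyshyn-Wright \cite{LW} to functor categories over non-symmetric bases. There the absent braiding is replaced by two commuting gradings: when the target is \textit{bigraded}, the functors that respect one grading form a category that inherits the other. A two-sided ideal of $\C$ is a subcategory stable under the canonical bigrading of $\C$, and $\Z(\C)$ is the category of bigraded endofunctors of $\C$. We therefore study an arbitrary exact module category $\M$ over a finite tensor category $\V$, together with its category $\B$ of graded endofunctors. Each object of $\M$ gives an adjunction of graded functors between $\V$ and $\M$, and forming functor categories turns this into an adjunction between $\M$ and $\B$. Using these adjunctions, we identify the thick $\V$-submodules of $\stab\M$ with the thick right ideals of $\stab\B$ that lie in a certain ideal $\Theta$ (Theorem \ref{thm:duality}). Central generation is the case $\M=\C$, $\V=\C\boxtimes\C^\rev$.

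Nakano, Vashaw, and Yakimov \cite{NVY2} conjectured that $\Spc(\stab\C)$ is always the projective spectrum of a subalgebra of the cohomology ring, which they call the \textit{categorical centre}. We prove that if $\Z(\C)$ has finitely generated cohomology and satisfies this conjecture, then so does every finite tensor category Morita equivalent to $\C$ (Corollary \ref{cor:reduction}). Hence this conjecture and the finite generation conjecture of Etingof and Ostrik \cite{EO}, taken together, reduce to the case of Drinfeld centres. We do not prove that case in general, but the reduction gives new families of examples. For a group-theoretical category attached to finite groups $K\subseteq G$, we find that the spectrum is the image of the cohomology variety of $K$ in that of $G$.

We now comment on the origins of the ingredients. We use graded categories only when they come from module categories, and in that case the functor categories involved are the ones studied by Etingof and Ostrik \cite{EO}. What we take from \cite{LW} is the language of two commuting gradings, in which we describe these functor categories and evaluation. The form of Theorem \ref{thm:duality} is modelled on the classical Morita correspondence for a projective module, with $\Theta$ in the role of the trace ideal. The use of the fact that $X$ is a retract of $X\otimes X^\vee\otimes X$ is standard in tensor triangular geometry. The descent of finite generation from $\Z(\C)$ to $\C$ is due to Negron and Plavnik \cite{NPl}.

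The paper is organized as follows. In \S\ref{sec:bg1} we recall graded categories, exact module categories, and thick ideals. In \S\ref{sec:rankone} we introduce rank-one functors, and in \S\ref{sec:duality} we use them to relate submodules and ideals. In \S\ref{sec:central} we prove central generation and determine the spectrum, and in \S\ref{sec:loc} we treat localizing subcategories. In \S\ref{sec:bg2} we recall cohomological support, and in \S\ref{sec:reduction} we prove the reduction theorem. We give examples in \S\ref{sec:gt} and \S\ref{sec:frob}.

\begin{para}[\textbf{Conventions and notation}]\label{para:conv}
We work over an algebraically closed field $k$ of arbitrary characteristic, and all categories and functors are $k$-linear. Finite tensor categories are rigid and have simple unit $\one$, as in \cite{EO,EGNO}. We write $\V^\rev$ for $\V$ with the reversed product, and $\boxtimes$ for Deligne's tensor product. We write $X^\vee$ for the dual of $X$ such that $(-)\otimes X^\vee$ is left adjoint to $(-)\otimes X$. The unqualified term \textit{ideal} means thick two-sided ideal.
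\end{para}

\section{Background I: Graded categories, module categories, and thick ideals}\label{sec:bg1}

\begin{para}[\textbf{Graded and bigraded categories}]\label{para:graded}
A left $\V$-module category $\M$ is a \textit{left $\V$-graded category} whose morphisms $m\to n$ of grade $X$ are the morphisms $X\act m\to n$. Graded functors between module categories are lax module functors \cite[\S 3]{LW}, and their structure maps are invertible when $\V$ is rigid. A \textit{$\V$-$\W$-bigraded category} is a category left graded by $\V\times\W^\rev$. Bimodule categories are examples, and in particular $\V$ is $\V$-$\V$-bigraded \cite[\S 5]{LW}.

If $\M$ is left $\V$-graded and $\N$ is $\V$-$\W$-bigraded, then left graded functors $\M\to\N$ form a right $\W$-graded category $[\M,\N]$, and this construction is 2-functorial \cite[\S 8, \S 10]{LW}. For module categories, this says that $\W$ acts pointwise on $\V$-module functors, and that this action commutes with precomposition. We write $[\M,\N]$ for the category of $k$-linear module functors.
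\end{para}

\begin{para}[\textbf{Exact module categories}]\label{para:exact}
Let $\V$ be a finite tensor category. A finite module category $\M$ is \textit{exact} if $P\act m$ is projective whenever $P\in\V$ is projective. For example, $\V$ is exact over itself. We use the following facts from \cite[\S 3]{EO}; see also \cite[Chapter 7]{EGNO}.
\begin{enumerate}
\item[(E1)] An exact module category is Frobenius: its projective and injective objects coincide.
\item[(E2)] Every module functor $b$ between exact module categories is exact. It has a left adjoint $b^L$ and a right adjoint $b^R$, and these are adjoints in the 2-category of module categories.
\item[(E3)] If $\M$ is exact and indecomposable, then $[\M,\M]$ is a finite tensor category under composition, called the \textit{dual} of $\V$. Its kernels and cokernels are pointwise.
\item[(E4)] A finite tensor category $\C$ is an indecomposable exact module category over $\C\boxtimes\C^\rev$, with $(X\boxtimes Y)\act W=X\otimes W\otimes Y$. The functor $Z\mapsto FZ\otimes(-)$ is a tensor equivalence from $\Z(\C)$ to the corresponding dual category.
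\item[(E5)] Finite tensor categories that are \textit{Morita equivalent}, meaning that one is a dual of the other up to reversal, have tensor equivalent centres.
\end{enumerate}
\end{para}

\begin{para}[\textbf{Thick subcategories}]\label{para:thick}
Let $\A$ be a Frobenius abelian category, with stable category $\stab\A$. A full subcategory of $\A$ is \textbf{thick} if it contains the projectives, is closed under direct summands, and contains the third term of each short exact sequence whose other two terms it contains. These are precisely the preimages of the thick subcategories of $\stab\A$, and we identify the two notions. We write $\thick S$ for the thick subcategory generated by $S$.

We call a functor between such categories \textbf{admissible} if it is exact and preserves projectives. An exact functor with an exact adjoint on either side is admissible. This applies to tensoring with an object on either side, to $X\act(-)$, and to the functors in (E2). We repeatedly use the following observation:
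\begin{equation}\label{eq:preimage}
\textit{The preimage of a thick subcategory under an admissible functor is thick.}
\end{equation}
A \textbf{thick submodule} of an exact $\V$-module category is a thick subcategory stable under each $X\act(-)$. A \textbf{thick right ideal} of a finite tensor category is a thick subcategory stable under each $(-)\otimes X$, and an \textbf{ideal} is one that is stable on both sides. We write $\gen{S}$ for the ideal generated by $S$.
\end{para}

\begin{para}[\textbf{The Balmer spectrum}]\label{para:spc}
By the triangle identities, $X$ is a retract of $X\otimes X^\vee\otimes X$, and similarly for the other dual. It follows that ideals are closed under duals, and that $\gen{\I\otimes\J}=\I\cap\J$ for all ideals $\I,\J$ of $\C$.

A proper ideal $\cP$ is \textbf{prime} if $\I\otimes\J\subseteq\cP$ implies that $\I\subseteq\cP$ or $\J\subseteq\cP$. The prime ideals form a space $\Spc(\stab\C)$, whose closed sets are the intersections of the \textbf{supports} $\sigma(X)=\{\cP\mid X\notin\cP\}$ \cite{NVY1}.

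If $\C$ is braided, then right ideals are ideals, and a proper ideal $\cP$ is prime iff $X\otimes Y\in\cP$ implies that $X\in\cP$ or $Y\in\cP$. In this case $X\in\gen{Y}$ iff $\sigma(X)\subseteq\sigma(Y)$ \cite[\S 4]{Bal}.
\end{para}

\section{Rank-one functors in the graded functor category}\label{sec:rankone}

In this section and the next, we fix a finite tensor category $\V$ and an indecomposable exact left $\V$-module category $\M$, and we put $\B=[\M,\M]$. Evaluation is an action of $\B$ on $\M$ that commutes with the action of $\V$, since $b(X\act m)\cong X\act b(m)$. Thus $\M$ is $\V$-$\B^\rev$-bigraded.

\begin{defn}\label{defn:theta}
For $m\in\M$, let $\hat m:\V\to\M$ be the graded functor $X\mapsto X\act m$. Let $\Hom_\V(m,-):\M\to\V$ be its right adjoint, the inner hom, which is graded by (E2). For $m,n\in\M$, the \textbf{rank-one functor} $\theta(m,n)\in\B$ is the composite
$$\theta(m,n)=\hat n\circ\Hom_\V(m,-)\;:\;\M\longrightarrow\M.$$
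We write $\Ev_m:\B\to\M$ for the functor $b\mapsto b(m)$.
\end{defn}

\begin{lem}\label{lem:adj}
For each $m\in\M$, the functor $\theta(m,-):\M\to\B$ is left adjoint to $\Ev_m$. Both functors are admissible.
\end{lem}
\begin{proof}
The assignment $n\mapsto\hat n$ is an equivalence $\M\simeq[\V,\M]$, with inverse given by evaluation at $\one$. Under this equivalence, $\Ev_m$ is precomposition with $\hat m$, and $\theta(m,-)$ is precomposition with $\Hom_\V(m,-)$. The 2-functor $[-,\M]$ is contravariant on 1-cells and covariant on 2-cells. It therefore sends the adjunction $\hat m\dashv\Hom_\V(m,-)$ to an adjunction $\theta(m,-)\dashv\Ev_m$.

Both functors are exact, because exactness in $\B$ is pointwise and the action of $\V$ is exact. So both are admissible, by \ref{para:thick}.
\end{proof}

\begin{lem}\label{lem:formulas}
Let $m,m',n\in\M$ and $b\in\B$. There are natural isomorphisms
\begin{enumerate}
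\item[\textnormal{(1)}] $\theta(m,n)(m')\cong\Hom_\V(m,m')\act n$,
\item[\textnormal{(2)}] $b\circ\theta(m,n)\cong\theta(m,b(n))$,
\item[\textnormal{(3)}] $\theta(m,n)\circ b\cong\theta(b^L(m),n)$.
\end{enumerate}
Furthermore, \textnormal{(4)} $n$ is a retract of $\theta(n,n)(n)$.
\end{lem}
\begin{proof}
Statement (1) is the definition. Statement (2) holds because $b\circ\hat n\cong\widehat{b(n)}$. For (3), the graded functor $\Hom_\V(m,-)\circ b$ is right adjoint to $b^L\circ\hat m\cong\widehat{b^L(m)}$, so it is isomorphic to $\Hom_\V(b^L(m),-)$. For (4), a triangle identity exhibits $\hat n$ as a retract of $\hat n\circ\Hom_\V(n,-)\circ\hat n$, and we evaluate at $\one$.
\end{proof}

\begin{defn}\label{defn:Theta}
We put $\Theta=\thick\{\theta(m,n)\mid m,n\in\M\}\subseteq\B$. By \ref{lem:formulas}(2),(3) and \eqref{eq:preimage}, $\Theta$ is an ideal of $\B$.
\end{defn}

\section{The relation between thick submodules and thick right ideals}\label{sec:duality}

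\begin{para}\label{para:JN}
Given a thick submodule $\N\subseteq\M$ and a thick right ideal $\J\subseteq\B$, we put
$$\bJ(\N)=\thick\{\theta(m,n)\mid m\in\M,\ n\in\N\},\qquad \bN(\J)=\thick\{b(m)\mid b\in\J,\ m\in\M\}.$$
By \ref{lem:formulas}(3) and \eqref{eq:preimage}, $\bJ(\N)$ is a thick right ideal, and it is contained in $\Theta$. Similarly, $\bN(\J)$ is a thick submodule, since $X\act b(m)\cong b(X\act m)$. Both constructions preserve inclusions.
\end{para}

\begin{thm}\label{thm:duality}
For all thick submodules $\N\subseteq\M$ and all thick right ideals $\J\subseteq\B$,
$$\bN(\bJ(\N))=\N,\qquad\bJ(\bN(\J))=\J\cap\Theta.$$
Hence $\bJ$ and $\bN$ are inverse order isomorphisms between the thick $\V$-submodules of $\stab\M$ and the thick right ideals of $\stab\B$ contained in $\Theta$. The submodule generated by an object $n$ corresponds to the right ideal generated by $\theta(n,n)$.
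\end{thm}
\begin{proof}
Fix $m'\in\M$. By \ref{lem:adj} and \eqref{eq:preimage}, the objects $b\in\B$ with $b(m')\in\N$ form a thick subcategory. By \ref{lem:formulas}(1), it contains $\theta(m,n)$ for all $m\in\M$ and $n\in\N$, so it contains $\bJ(\N)$. Thus $\bN(\bJ(\N))\subseteq\N$. The reverse inclusion is \ref{lem:formulas}(4).

Next fix $m\in\M$. By \ref{lem:adj} and \eqref{eq:preimage}, the objects $n\in\M$ with $\theta(m,n)\in\J$ form a thick subcategory. It contains $b(m')$ for all $b\in\J$ and $m'\in\M$, because $\theta(m,b(m'))\cong b\circ\theta(m,m')$ and $\J$ is a right ideal. So it contains $\bN(\J)$. Thus $\bJ(\bN(\J))\subseteq\J\cap\Theta$.

Conversely, let $b\in\J\cap\Theta$. The objects $d\in\B$ with $b\circ d\in\bJ(\bN(\J))$ form a thick subcategory. It contains each $\theta(m,m')$, because $b\circ\theta(m,m')\cong\theta(m,b(m'))$ and $b(m')\in\bN(\J)$. So it contains $\Theta$. Since $\Theta$ is an ideal and $b\in\Theta$, we may take $d=b^R\circ b$. But $b$ is a retract of $b\circ b^R\circ b$, so $b\in\bJ(\bN(\J))$.

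Finally, let $\N$ be generated by $n$, and let $\J$ be generated by $\theta(n,n)$. Then $\J\subseteq\bJ(\N)\subseteq\Theta$, so $\bN(\J)\subseteq\N$. Also $n\in\bN(\J)$ by \ref{lem:formulas}(4). Hence $\bN(\J)=\N$, and so $\J=\bJ(\N)$.
\end{proof}

\section{Central generation and the Balmer spectrum}\label{sec:central}

\begin{para}\label{para:specialize}
Let $\C$ be a finite tensor category, and write $\Z=\Z(\C)$. We apply \S\ref{sec:duality} with $\V=\C\boxtimes\C^\rev$ and $\M=\C$, and we identify $\B$ with $\Z$ by (E4).

The simple objects of $\V$ have the form $X\boxtimes Y$, and every object of $\V$ has finite length. Hence the thick submodules of $\M$ are precisely the ideals of $\C$. Since $\Z$ is braided, its thick right ideals are precisely its ideals.

We have $\Ev_X(Z)=FZ\otimes X$, so $\bN(\J)=\gen{F\J}$ for each ideal $\J$ of $\Z$. In particular $F=\Ev_\one$ is admissible, with left adjoint $\mathsf{I}=\theta(\one,-)$. By \ref{lem:adj} and uniqueness of adjoints, $\theta(X,Y)\cong\mathsf{I}(Y\otimes X^\vee)$. We put
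$$c(X)=\theta(X,X)\cong\mathsf{I}(X\otimes X^\vee),\qquad L=c(\one)\cong\mathsf{I}(\one).$$
\end{para}

\begin{thm}\label{thm:central}
Let $\C$ be a finite tensor category.
\begin{enumerate}
\item[\textnormal{(1)}] $\gen{X}=\gen{Fc(X)}$ for all $X\in\C$. Hence every ideal of $\stab\C$ is generated by objects of the Drinfeld centre.
\item[\textnormal{(2)}] The map $\J\mapsto\gen{F\J}$ is an order isomorphism from the ideals of $\stab\Z$ contained in $\gen{L}$ to the ideals of $\stab\C$. It sends $\gen{c(X)}$ to $\gen{X}$. In particular, $X\in\gen{Y}$ iff $c(X)\in\gen{c(Y)}$.
\item[\textnormal{(3)}] Let $\J$ be any ideal of $\Z$, and let $X\in\C$ and $Z\in\Z$. Then $X\in\gen{F\J}$ iff $c(X)\in\J$, and $FZ\in\gen{F\J}$ iff $\gen{Z}\cap\gen{L}\subseteq\J$.
\end{enumerate}
\end{thm}
\begin{proof}
By Theorem \ref{thm:duality}, $\bJ(\gen{X})=\gen{c(X)}$. Taking $X=\one$ gives $\Theta=\bJ(\C)=\gen{L}$, and (2) follows. Since $F$ is an admissible tensor functor, $\bN(\gen{Z})=\gen{FZ}$ for all $Z\in\Z$, and taking $Z=c(X)$ gives (1).

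For (3), Theorem \ref{thm:duality} shows that an ideal $\I$ of $\C$ lies in $\bN(\J)$ iff $\bJ(\I)\subseteq\J\cap\Theta$, i.e.~iff $\bJ(\I)\subseteq\J$. We apply this to $\I=\gen{X}$, for which $\bJ(\I)=\gen{c(X)}$, and to $\I=\bN(\gen{Z})$, for which $\bJ(\I)=\gen{Z}\cap\gen{L}$.
\end{proof}

\begin{thm}\label{thm:spc}
For every finite tensor category $\C$, Vashaw's map
$$f:\Spc(\stab\C)\to\Spc(\stab\Z),\qquad f(\cP)=F^{-1}(\cP),$$
is a homeomorphism onto the closed subspace $\sigma(L)$. Its inverse is $\Q\mapsto\gen{F\Q}$, and $f(\sigma(X))=\sigma(c(X))$ for all $X\in\C$.
\end{thm}
\begin{proof}
Let $\cP$ be a prime ideal of $\C$. Central objects commute with all objects, so $\gen{FZ}\otimes\gen{FZ'}\subseteq\gen{F(Z\otimes Z')}$ for all $Z,Z'\in\Z$. Hence $F^{-1}(\cP)$ is prime, as shown in \cite{Va}. By \ref{thm:central}(1) we have $\gen{FL}=\C$, so $f(\cP)\in\sigma(L)$. Also by \ref{thm:central}(1), $\gen{F(f(\cP))}=\cP$.

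Now let $\Q$ be a prime ideal of $\Z$ with $L\notin\Q$, and put $\cP=\gen{F\Q}$. Since $\Q$ is prime, $\gen{Z}\cap\gen{L}\subseteq\Q$ iff $Z\in\Q$. So $F^{-1}(\cP)=\Q$ by \ref{thm:central}(3), and in particular $\cP$ is proper.

To see that $\cP$ is prime, suppose that $\I\otimes\I'\subseteq\cP$, and that there are objects $X\in\I$ and $Y\in\I'$ outside $\cP$. By \ref{thm:central}(1), $Fc(X)\otimes Fc(Y)\in\I\otimes\I'$, so $c(X)\otimes c(Y)\in F^{-1}(\cP)=\Q$. But by \ref{thm:central}(3), neither factor lies in $\Q$. This contradicts the primeness of $\Q$.

Thus $f$ is a bijection onto $\sigma(L)$. It is continuous, since $f^{-1}(\sigma(Z))=\sigma(FZ)$. By \ref{thm:central}(1), $\sigma(X)=f^{-1}(\sigma(c(X)))$. Moreover $\sigma(c(X))\subseteq\sigma(L)$, since $c(X)\in\gen{L}$. So $f(\sigma(X))=\sigma(c(X))$, and hence the injection $f$ is a closed map.
\end{proof}

\begin{rem}\label{rem:finite}
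Finiteness enters the proof through \ref{lem:formulas}(1). The inner hom $\Hom_\V(X,\one)$ has finite length in $\C\boxtimes\C^\rev$, so $Fc(X)\cong\Hom_\V(X,\one)\act X$ has a finite filtration with quotients $S\otimes X\otimes S'$, where $S$ and $S'$ are simple.

For a finite-dimensional Hopf algebra $H$ with Drinfeld double $D(H)$, our results say that every ideal of the stable category of $H$ is generated by restrictions of $D(H)$-modules. They also identify the spectrum for $H$ with the support of $D(H)\otimes_H k$.
\end{rem}

\begin{rem}\label{rem:lavish}
Negron and Pevtsova prove that any \textit{lavish} support theory classifies the ideals of $\stab\C$, provided that all ideals are generated by objects centralizing the simple objects \cite[Proposition 5.2]{NP}. By \ref{thm:central}(1), this proviso always holds. So \cite[Theorem 5.1]{NP} is true without the Chevalley hypothesis.
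\end{rem}

\section{Localizing submodules and localizing ideals}\label{sec:loc}

We return to the setting of \S\ref{sec:rankone} and extend Theorem \ref{thm:duality} to objects of infinite length.

\begin{para}\label{para:ind}
If $\A$ is a finite Frobenius category, then $\Ind\A$ is the category of all modules over a finite-dimensional self-injective algebra. Its projectives are the filtered colimits of projectives of $\A$. Its stable category $\Stab\A$ is compactly generated by the objects of $\A$. A thick subcategory of $\Ind\A$ is \textbf{localizing} if it is closed under direct sums, and we write $\Loc S$ for the one generated by $S$. Localizing submodules and ideals are defined by requiring stability under the actions of objects of finite length.

Admissible functors extend along filtered colimits to admissible functors that preserve direct sums. This applies to $\Ev_m$ and $\theta(m,-)$ for $m\in\M$. In the same way, the action of $\V$ on $\M$ and the products of $\V$ and $\B$ extend to pairings that are admissible and preserve direct sums in each variable. By naturality, \ref{lem:formulas}(1) and (3) hold for $n\in\Ind\M$, and \ref{lem:formulas}(2) holds for $b\in\Ind\B$.
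\end{para}

\begin{lem}\label{lem:big}
\textnormal{(1)} Each $n\in\Ind\M$ lies in $\Loc\{\theta(m,n)(m')\mid m,m'\in\M\}$. \textnormal{(2)} Each $b\in\Loc\Theta$ lies in $\Loc\{b\circ\theta(m,m')\mid m,m'\in\M\}$.
\end{lem}
\begin{proof}
We use idempotent objects in the manner of Rickard \cite{Ri}. Let $\K$ be an ideal of a finite tensor category $\W$. By localization at a set of compact objects \cite{Nee}, there is a triangle $e\to\one\to e'$ in $\Stab\W$ such that $e\in\Loc\K$ and there are no nonzero maps from $\K$ to $e'$. For $K\in\K$ and $X\in\W$, the stable hom spaces $\Hom(X,K\otimes e')$ and $\Hom(X,e'\otimes K)$ each have the form $\Hom(K',e')$ with $K'\in\K$, by duality. Hence $K\otimes e'=0=e'\otimes K$ in $\Stab\W$.

For (1), take $\W=\V$ and $\K=\thick\{\Hom_\V(m,m')\mid m,m'\in\M\}$. This is an ideal, since
$$X\otimes\Hom_\V(m,m')\cong\Hom_\V(m,X\act m'),\qquad\Hom_\V(m,m')\otimes X\cong\Hom_\V(X^\vee\act m,m').$$
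For $m\in\M$, the object $e'\act m$ is a retract of $(e'\otimes\Hom_\V(m,m))\act m=0$, by \ref{lem:formulas}(1),(4). Since $\M$ generates $\Stab\M$, we get $e'\act n=0$ for all $n\in\Ind\M$. Thus $n\cong e\act n$ in $\Stab\M$, and this object lies in the localizing subcategory generated by the objects $\Hom_\V(m,m')\act n\cong\theta(m,n)(m')$.

For (2), take $\W=\B$ and $\K=\Theta$. Then $b\circ e'=0$ for all $b\in\Loc\Theta$. So $b\cong b\circ e$ in $\Stab\B$, and $e$ lies in the localizing subcategory generated by the rank-one functors.
\end{proof}

\begin{thm}\label{thm:loc}
Define $\bJ$ and $\bN$ as in \ref{para:JN}, with $\Loc$ in place of $\thick$ and with $m$ still ranging over $\M$. Then $\bJ$ and $\bN$ are inverse order isomorphisms between the localizing submodules of $\Stab\M$ and the localizing right ideals of $\Stab\B$ contained in $\Loc\Theta$.
\end{thm}
\begin{proof}
Since $\Ind\M=\Loc\M$, each $\bJ(\N)$ lies in $\Loc\Theta$. By \ref{para:ind}, the first two paragraphs of the proof of \ref{thm:duality} give $\bN(\bJ(\N))\subseteq\N$ and $\bJ(\bN(\J))\subseteq\J$. The first inclusion is an equality by \ref{lem:big}(1). For $b\in\J$, the right ideal $\bJ(\bN(\J))$ contains each $\theta(m,b(m'))\cong b\circ\theta(m,m')$. So when $\J\subseteq\Loc\Theta$, the second inclusion is an equality by \ref{lem:big}(2).
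\end{proof}

Specializing as in \ref{para:specialize}, we obtain

\begin{cor}\label{cor:loc}
For every finite tensor category $\C$, the localizing two-sided ideals of $\Stab\C$ correspond bijectively to the localizing ideals of $\Stab\Z(\C)$ contained in $\Loc\gen{L}$. Each is generated by the image under $F$ of the corresponding ideal.
\end{cor}

\section{Background II: Cohomological support and the categorical centre}\label{sec:bg2}

\begin{para}[\textbf{Two conjectures}]\label{para:conj}
Let $\HH(\C)$ be the even part of $\Ext^*_\C(\one,\one)$, a commutative graded algebra. Omitting the odd part does not change any of the spectra below. A class $g$ acts on $\Ext_\C^*(X,Y)$ by composition with $g\otimes Y$, or equivalently with $g\otimes X$. Etingof and Ostrik \cite{EO} conjecture that every $\C$ satisfies
\begin{enumerate}
\item[(Fg)] $\HH(\C)$ is finitely generated, and each $\Ext^*_\C(X,Y)$ is a finite $\HH(\C)$-module.
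\end{enumerate}

The \textbf{categorical centre} $\Cen\C\subseteq\HH(\C)$ is spanned by the homogeneous classes $g$ such that $g\otimes S=S\otimes g$ for all simple objects $S$. If $\C$ is braided, then $\Cen\C=\HH(\C)$. Nakano, Vashaw, and Yakimov \cite{NVY2} associate to each prime ideal $\cP$ the homogeneous prime ideal $\rho(\cP)$ of $\Cen\C$ generated by the homogeneous $g$ with $\cone(g)\notin\cP$. They conjecture that every $\C$ satisfies
\begin{enumerate}
\item[(Sp)] $\rho$ is a homeomorphism $\Spc(\stab\C)\to\Proj\Cen\C$, and the ideals of $\stab\C$ are classified by the specialization closed subsets of $\Proj\Cen\C$.
\end{enumerate}
\end{para}

\begin{para}[\textbf{Support varieties}]\label{para:supp}
Let $R\subseteq\Cen\C$ be a finitely generated graded subalgebra over which each $\Ext^*_\C(X,Y)$ is finite. Let $V_R(X)\subseteq\Proj R$ be the support of $\Ext^*_\C(X,X)$. It is cut out by the homogeneous $g\in R$ for which $g\otimes X$ is nilpotent, and it contains the support of each $\Ext_\C^*(X,Y)$. We use the following facts.
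\begin{enumerate}
\item[(V1)] For each specialization closed $W\subseteq\Proj R$, the objects $X$ with $V_R(X)\subseteq W$ form an ideal.
\item[(V2)] If $g_1,\dots,g_r\in R$ are homogeneous of positive degree, then $V_R(\cone(g_1)\otimes\dots\otimes\cone(g_r))$ is the zero locus of $g_1,\dots,g_r$. In particular, every closed set has the form $V_R(X)$.
\end{enumerate}
Statement (V2) and the thickness in (V1) are standard \cite{BPW,NVY2}. We recall why (V1) holds on both sides. The natural transformation $g\otimes X-X\otimes g$ vanishes on simple objects, so it is nilpotent on every object, by induction on length. Its two terms commute, so $g\otimes X$ is nilpotent iff $X\otimes g$ is. Hence $V_R(X\otimes Y)\subseteq V_R(X)\cap V_R(Y)$.

We write $V$ for $V_R$ when $R=\Cen\C$.
\end{para}

\begin{defn}\label{defn:classified}
We say that $\C$ is \textbf{cohomologically classified} if $\Cen\C$ is finitely generated, each $\Ext_\C^*(X,Y)$ is finite over it, and $V(X)\subseteq V(Y)$ implies $X\in\gen{Y}$. The converse implication holds by (V1).
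\end{defn}

The following lemma is a form of the usual recognition of the spectrum from a classification of ideals \cite{Bal,BKS,NVY1}.

\begin{lem}\label{lem:classified}
If $\C$ is cohomologically classified, then it satisfies \textnormal{(Fg)} and \textnormal{(Sp)}. The converse holds if $\C$ is braided.
\end{lem}
\begin{proof}
Suppose that $\C$ is cohomologically classified. Then (Fg) is immediate. Consider the maps
$$W\mapsto\I_W=\{X\mid V(X)\subseteq W\},\qquad\I\mapsto\textstyle\bigcup_{Y\in\I}V(Y)$$
between specialization closed subsets and ideals. By (V2), the composite starting from $W$ is the identity. If $V(X)\subseteq\bigcup_{Y\in\I}V(Y)$, then $V(X)\subseteq V(Y)$ for a single $Y\in\I$, since $V(X)$ has finitely many generic points and $\I$ is closed under direct sums. So $X\in\I$, and the two maps are inverse.

By \ref{para:spc}, $\I_W$ is therefore prime iff the complement of $W$ is nonempty and any two of its points have a common specialization in it. Choosing a point $\p$ of the complement whose closure has least dimension, we see that this holds iff the complement is the set of generalizations of one point $\p$. So the primes are the ideals $\cP_\p=\{X\mid\p\notin V(X)\}$. The bijection $\p\mapsto\cP_\p$ carries $V(X)$ to $\sigma(X)$, so it is a homeomorphism by (V2). Also by (V2), $\rho(\cP_\p)=\p$. This proves (Sp).

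Conversely, suppose that $\C$ is braided and satisfies (Fg) and (Sp), and let $X\in\C$. The closed set $\rho(\sigma(X))$ is the zero locus of some $g_1,\dots,g_r$. Put $Y=\cone(g_1)\otimes\dots\otimes\cone(g_r)$. By the definition of $\rho$ we have $\sigma(Y)=\sigma(X)$, so $\gen{X}=\gen{Y}$ by \ref{para:spc}. Hence $V(X)=V(Y)=\rho(\sigma(X))$, by (V1) and (V2). Since $\rho$ is injective, an inclusion of the sets $V$ gives an inclusion of the sets $\sigma$, and the result follows from \ref{para:spc}.
\end{proof}

\section{Reduction of the spectrum conjecture to Drinfeld centres}\label{sec:reduction}

Let $\C$ be a finite tensor category with centre $\Z$, and let $R$ be the image of the homomorphism $F:\HH(\Z)\to\HH(\C)$. Half-braidings are natural in the central object, so $R\subseteq\Cen\C$. We regard $\Proj R$ as a closed subset of $\Proj\HH(\Z)$.

\begin{lem}\label{lem:suppc}
Suppose that $\Z$ satisfies \textnormal{(Fg)}. Then each $\Ext_\C^*(Y,X)$ is a finite $R$-module, and $V(c(X))=V_R(X)$ for all $X\in\C$.
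\end{lem}
\begin{proof}
The exact adjoint functors of \ref{lem:adj} give isomorphisms
$$\Ext^*_\Z(\theta(X,Y),Z)\cong\Ext^*_\C(Y,FZ\otimes X),$$
natural with respect to extension classes in $Z$. Since $\Z$ is braided, a class $\zeta\in\HH(\Z)$ acts on the left side by composition with $Z\otimes\zeta$. So it acts on the right side by composition with $FZ\otimes F\zeta\otimes X$.

Taking $Z=\one$ gives the finiteness claim. Taking also $Y=X$ shows that $V_R(X)$ is the support of $\Ext_\Z^*(c(X),\one)$, which lies in $V(c(X))$. Taking instead $Y=X$ and $Z=c(X)$ shows that $\zeta$ annihilates $\Ext^*_\Z(c(X),c(X))$ whenever $F\zeta\otimes X=0$. This gives the reverse inclusion.
\end{proof}

\begin{thm}\label{thm:reduction}
If $\Z(\C)$ is cohomologically classified, then so is $\C$, and there are homeomorphisms
$$\Spc(\stab\C)\;\cong\;\Proj\Cen\C\;\cong\;\Proj R.$$
\end{thm}
\begin{proof}
The algebra $R$ is finitely generated, and by \ref{lem:suppc}, $\HH(\C)$ is finite over it. So $\Cen\C$ is finite over $R$ and is finitely generated, and each $\Ext_\C^*(X,Y)$ is finite over $\Cen\C$. The inclusion of $R$ induces a finite surjection $\pi:\Proj\Cen\C\to\Proj R$, and $V_R(X)=\pi(V(X))$ for all $X$.

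By \ref{thm:central}(2), the hypothesis on $\Z$, and \ref{lem:suppc}, in that order,
\begin{equation}\label{eq:chain}
X\in\gen{Y}\iff c(X)\in\gen{c(Y)}\iff V(c(X))\subseteq V(c(Y))\iff V_R(X)\subseteq V_R(Y).
\end{equation}
In particular, $V(X)\subseteq V(Y)$ implies $X\in\gen{Y}$. So $\C$ is cohomologically classified, and \ref{lem:classified} gives the first homeomorphism.

Since $\pi$ is a closed surjection, it remains to prove that it is injective. Suppose that $\pi(\p)=\pi(\p')$. By (V2), there are objects $X$ and $X'$ such that $V(X)$ and $V(X')$ are the closures of $\p$ and $\p'$. Both $V_R(X)$ and $V_R(X')$ are then the closure of $\pi(\p)$, so $\gen{X}=\gen{X'}$ by \eqref{eq:chain}. Hence $V(X)=V(X')$ by (V1), and $\p=\p'$.
\end{proof}

Combining this with \ref{lem:classified} and (E5), we obtain

\begin{cor}\label{cor:reduction}
If $\Z(\C)$ satisfies \textnormal{(Fg)} and \textnormal{(Sp)}, then so does every finite tensor category Morita equivalent to $\C$. Consequently, all finite tensor categories satisfy \textnormal{(Fg)} and \textnormal{(Sp)} if and only if all their Drinfeld centres do.
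\end{cor}

\section{Example: Group-theoretical categories}\label{sec:gt}

\begin{para}\label{para:gt}
Let $G$ be a finite group with a normalized 3-cocycle $\omega$, and let $\Vect_G^\omega$ be the associated category of $G$-graded vector spaces. Let $K\subseteq G$ be a subgroup with a 2-cochain $\psi$ that makes the twisted group algebra $A=k_\psi K$ an algebra in $\Vect_G^\omega$. The \textbf{group-theoretical category} $\C(G,\omega,K,\psi)$ is the category of $A$-bimodules in $\Vect_G^\omega$ \cite{Os}. It is Morita equivalent to $\Vect_G^\omega$. It need not be braided, and it is not semisimple when the characteristic of $k$ divides $|K|$.

Examples include $\Rep G$ and the representation categories of the smash coproducts of \cite{BW}, whose spectra were computed in \cite{NVY1,Va}. They also include the representation categories of the Hopf algebras built from exact factorizations of $G$ \cite{Sch2}.
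\end{para}

\begin{lem}\label{lem:double}
The category $\Z=\Z(\Vect_G^\omega)$ is cohomologically classified, and $\HH(\Z)=\HH(\Rep G)$.
\end{lem}
\begin{proof}
Each $X\in\Z$ is a $G$-graded vector space, and its half-braiding preserves the decomposition by conjugacy classes. So its component $X_e$ of neutral degree is functorially a direct summand of $X$ in $\Z$. The objects concentrated in neutral degree form a tensor subcategory equivalent to $\Rep G$, which is thus a direct factor of $\Z$ as an abelian category. In particular, the inclusion $\Rep G\to\Z$ is admissible and preserves $\Ext$ groups. Hence $\HH(\Z)=\HH(\Rep G)$, and
$$\Ext_\Z^*(X,Y)\cong\Ext_G^*((X\otimes Y^\vee)_e,k).$$
So (Fg) follows from the Evens--Venkov theorem.

Put $a(X)=(X\otimes X^\vee)_e$, which lies in $\gen{X}$. The evaluation $X\otimes X^\vee\to\one$ factors through $a(X)$, so $X$ is a retract of $a(X)\otimes X$. Thus $\gen{X}=\gen{a(X)}$, and by (V1), $V(X)$ is the usual support variety of the $G$-module $a(X)$.

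Benson, Carlson, and Rickard \cite{BCR} proved that $\Rep G$ is cohomologically classified. So if $V(X)\subseteq V(Y)$, then $a(X)$ lies in the ideal of $\Rep G$ generated by $a(Y)$. By \eqref{eq:preimage} the same is true in $\Z$, and hence $X\in\gen{Y}$.
\end{proof}

\begin{thm}\label{thm:gt}
Every group-theoretical category $\C=\C(G,\omega,K,\psi)$ satisfies \textnormal{(Fg)} and \textnormal{(Sp)}. The space $\Spc(\stab\C)$ is homeomorphic to the image of the map
$$\Proj\HH(\Rep K)\longrightarrow\Proj\HH(\Rep G)$$
induced by restriction. In particular, it does not depend on $\omega$ or $\psi$.
\end{thm}
\begin{proof}
The first claim follows from \ref{lem:double}, \ref{lem:classified}, and \ref{cor:reduction}. For the second, we identify the algebra $R$ of \S\ref{sec:reduction}.

The bimodules supported in degrees in $K$ form a direct factor of $\C$. This factor is a tensor subcategory equivalent to $\Rep K$, by the functor that takes the neutral component with the conjugation action. So $\HH(\C)=\HH(\Rep K)$.

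Under the equivalence $\Z(\Vect_G^\omega)\simeq\Z(\C)$, the functor $F$ sends $Z$ to $Z\otimes A$, with the left action defined by the half-braiding \cite{Sch1}. On $\Rep G$, this is restriction to $K$. Thus $R$ is the image of the restriction map in cohomology. Since $\HH(\Rep K)$ is finite over $R$, the image in the statement is $\Proj R$, and Theorem \ref{thm:reduction} applies.
\end{proof}

\section{Example: The Morita classes of Frobenius kernels}\label{sec:frob}

\begin{para}\label{para:frob}
Suppose that $k$ has positive characteristic. Let $G$ be a Frobenius kernel, of any height, in a semisimple algebraic group in very good characteristic or in a Borel subgroup of such a group. Friedlander and Negron \cite{FN} proved that $\Z(\Rep G)$ satisfies (Fg). Negron \cite{Ne} proved that the ideals of its stable category are classified by cohomological support. Thus $\Z(\Rep G)$ is cohomologically classified.

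The Morita class of $\Rep G$ contains the convolution categories of $K$-biequivariant coherent sheaves on $G$, for all closed subgroup schemes $K\subseteq G$, and their twists by 2-cocycles on $K$ \cite{Ge}. The spectrum was computed for $K=G$ in \cite{FP} and for $K=1$ in \cite{NP}. Theorem \ref{thm:reduction} and \ref{lem:classified} now cover the whole class:
\end{para}

\begin{thm}\label{thm:frob}
Let $G$ be as in \ref{para:frob}, and let $\C$ be a finite tensor category Morita equivalent to $\Rep G$. Then $\C$ satisfies \textnormal{(Fg)} and \textnormal{(Sp)}. The space $\Spc(\stab\C)$ is homeomorphic to the closed subset of $\Proj\HH(\Z(\Rep G))$ defined by the kernel of $\HH(\Z(\Rep G))\to\HH(\C)$.
\end{thm}

\end{document}
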